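\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\pr}{pr}
\newcommand\F{\mathbb{F}}
\newcommand\E{\mathbb{E}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\title{Counting transitive and primitive groups of degree $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A transitive group of degree $n$ is a subgroup of $S_n$ with a single orbit. In 1993, Pyber showed that there are at least $2^{cn^2/\log n}$ such groups when $n$ is a power of $2$, and in 2000 Lucchini, Menegazzo and Morigi gave the upper bound $2^{Cn^2/\sqrt{\log n}}$. We close this gap by proving an upper bound of $2^{Cn^2/\log n}$ for all $n$. For powers of a fixed prime we also find the constant in the exponent; for powers of $2$ the number of groups is $2^{(1/(8\pi)+o(1))n^2/\log_2 n}$. We close the corresponding gap for primitive groups too, showing that they form at most $n^{C\log n/\log\log n}$ conjugacy classes. The proofs adapt a greedy construction used by Ashford and Riordan to count racks.
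\end{abstract}

\section{Introduction}

A \emph{permutation group of degree $n$} is a subgroup of the symmetric group $S_n$. It is \emph{transitive} if it has one orbit on $[n]$, and \emph{primitive} if in addition it preserves no non-trivial partition of $[n]$. We write $t(n)$ for the number of transitive subgroups of $S_n$ and $t'(n)$ for the number of their conjugacy classes, so $t'(n)\le t(n)\le n!\,t'(n)$. The number of conjugacy classes of primitive subgroups is denoted by $\pr(n)$.\footnote{All groups are finite, permutations act on the right, and logarithms are to base $2$ unless another base is shown.}

For small degrees there are complete lists. Holt and Royle \cite{HRo} catalogued the transitive groups of degree less than $48$, and Holt, Royle and Tracey \cite{HRT} those of degree $48$. The numbers depend heavily on the factorisation of $n$; for instance, Cannon and Holt \cite{CH} found that $t'(32)=2\,801\,324$, whereas $t'(31)=12$.

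The asymptotic problem goes back to Pyber \cite{Pyb}, who proved that $t(n)\ge 2^{cn^2/\log n}$ when $n$ is a power of $2$. Following work of Pyber and of Lucchini \cite{Luc}, the upper bound $2^{Cn^2/\sqrt{\log n}}$ was proved for all $n$ by Lucchini, Menegazzo and Morigi \cite{LMM}. For primitive groups, Pyber and Shalev \cite{PS} showed that $\pr(n)\le n^{C\log n}$, and that $\pr(n)\ge n^{c\log n/\log\log n}$ infinitely often. Jaikin-Zapirain and Pyber \cite{JP} lowered the upper bound to $n^{C\log n/\sqrt{\log\log n}}$. To our knowledge neither gap has been narrowed since, although several neighbouring problems have been solved. Roney-Dougal and Tracey \cite{RT} showed that $S_n$ has $2^{(1/16+o(1))n^2}$ subgroups in all, Xia and Zheng \cite{XZ} enumerated minimally transitive groups, and Su and Xia \cite{SX} counted their orbital partitions in proving the McKay--Praeger conjecture.

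We show that in both problems the lower bound has the correct order in the exponent. For transitive groups of prime power degree we determine the exponent asymptotically.

\begin{theorem}\label{thmT}
There is a constant $C$ such that $t(n)\le 2^{Cn^2/\log n}$ for all $n\ge2$.
\end{theorem}

\begin{theorem}\label{thmS}
Let $p$ be a prime and let $c_p=3/\bigl(2\pi p^2(p^2-1)\bigr)$. As $n\to\infty$ through powers of $p$, both $t(n)$ and $t'(n)$ are equal to
\[ p^{(c_p+o(1))n^2/\log_p n}. \]
\end{theorem}

\begin{theorem}\label{thmP}
There is a constant $C$ such that $\pr(n)\le n^{C\log n/\log\log n}$ for all $n\ge3$.
\end{theorem}

It follows that, up to conjugacy, there are $2^{\Theta(n^2/\log n)}$ transitive groups and $n^{\Theta(\log n/\log\log n)}$ primitive groups of degree at most $n$. The lower bounds come from a known construction, which we recall in Section~\ref{extsec}; the upper bounds are new.

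The earlier upper bounds rest on estimates for the number of generators. A transitive group can need order $n/\sqrt{\log n}$ generators \cite{KN}, so we must show instead that most generators have few possible values. For this we use the central idea in Ashford and Riordan's enumeration of racks \cite{AR}. They select a few operators greedily, each joining as many orbits as possible, so that every other operator changes little and is cheap to describe. We do the same with the index of a subgroup in place of the number of orbits. The argument also has something in common with the method of Kleitman and Winston \cite{KW}. Through the results quoted in the next section, our theorems depend on the classification of finite simple groups.

\section{Wreath product representations of groups}
\label{wrsec}

An element $g$ of the wreath product $L\wr S_m$ consists of a permutation $x\mapsto xg$ of $[m]$ and \emph{coordinates} $\gamma_x(g)\in L$ for $x\in[m]$, with
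\[ \gamma_x(gh)=\gamma_x(g)\gamma_{xg}(h). \]
The \emph{top} of a subgroup $G$ is its image in $S_m$. The map $\gamma_x$ is a homomorphism on the stabiliser $G_x$.

\begin{definition}
A subgroup $G\le L\wr S_m$ is \emph{full} if its top is transitive and $\gamma_x(G_x)=L$ for one, and hence every, $x\in[m]$.
\end{definition}

For a group $G$, let $d(G)$ be its minimum number of generators, and let $d^*(G)$ be the maximum of $d(N)$ over subnormal subgroups $N$. Let $a(G)$ be the logarithm of the product of the orders of the abelian composition factors of $G$. We use without comment the fact that $d(G)\le m$ for all $G\le S_m$. The next two lemmas are standard.

\begin{lemma}\label{embed}
If $G\le F\wr S_m$ has transitive top and $L=\gamma_1(G_1)$, then $G$ is conjugate under $F^m$ to a full subgroup of $L\wr S_m$.
\end{lemma}
\begin{proof}
Choose $t_x\in G$ taking $1$ to $x$, with $t_1=1$. For $g\in G$ we have
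\begin{equation}\label{coord}
\gamma_1(t_x)\,\gamma_x(g)\,\gamma_1(t_{xg})^{-1}=\gamma_1(t_xgt_{xg}^{-1})\in L.
\end{equation}
The left side is the $x$-coordinate of $ugu^{-1}$, where $u\in F^m$ has coordinates $\gamma_1(t_x)$.
\end{proof}

\begin{lemma}\label{crude}
If $G\le L\wr S_m$ is full with top $R$, then $d(G)\le m(1+d^*(L))$ and $a(G)\le a(R)+m\,a(L)$.
\end{lemma}
\begin{proof}
Let $N=G\cap L^m$, and let $N^x$ consist of the elements of $N$ whose first $x-1$ coordinates are trivial. Then $N^x/N^{x+1}\cong\gamma_x(N^x)\trianglelefteq\gamma_x(N)\trianglelefteq L$. So $N$ has a series with $m$ factors, each isomorphic to a subnormal subgroup of $L$.
\end{proof}

Suppose that a group $J$ acts on $[m]$. By a \emph{block module} for $J$ we mean a non-zero finite $\F_pJ$-module, for some prime $p$, which is a direct sum of $m$ subspaces that $J$ permutes as it permutes $[m]$. We collect here the published results that we need. The implied constants are absolute.

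\begin{theorem}\label{known}\leavevmode
\begin{enumerate}
\item If $J$ is transitive on $[m]$, where $m\ge2$, then every submodule of a block module $M$ is generated by $O(\dim M/\sqrt{\log m})$ elements \textup{(\cite{LMM}, extending \cite{BKR}; see also \cite{Tra})}.
\item If $F$ is a primitive group of degree $q\ge2$, then $d^*(F)=O(\log q)$. If $F$ is an irreducible primitive subgroup of $\GL_u(p)$, then $d^*(F)=O(\log 2u)$ \textup{\cite{HR}}.
\item If $F$ is a primitive group of degree $q$, then $a(F)\le4\log q$ \textup{\cite{Pyb}}.
\item If $Y\le S_b$ is a $p$-group, then $|Y:[Y,Y]|\le p^{b/p}$ \textup{\cite{KP}}.
\item A non-abelian simple group $T$ has $d(T)=2$ and $|\Out(T)|=O(\log\mu(T))$, where $\mu(T)$ is the least index of a proper subgroup \textup{(see \cite{GMP} for the latter)}.
\item The $d$-generated primitive subgroups of $S_n$ form at most $n^{O(d)}$ conjugacy classes \textup{\cite{JP}}.
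\item A group has at most $n^{O(1)}$ core-free maximal subgroups of index $n$ \textup{\cite{LPS}}.
\end{enumerate}
\end{theorem}

A transitive group $R$ of degree $b>1$ is conjugate to a full subgroup of $F\wr S_{b/q}$, with $F$ primitive of some degree $q\ge2$. Since $1+\log q\le q$, item 3, Lemma~\ref{crude} and induction give
\begin{equation}\label{atrans}
a(R)\le 4(b/q-1)+4(b/q)\log q\le4(b-1).
\end{equation}
We can also arrange for the top to have few generators while the blocks remain small.

\begin{lemma}\label{toplem}
For large $k$, every transitive group of degree $k$ has a system of blocks of size $b\le(\log k)^8$, possibly with $b=1$, on which it induces a group $R$ with $d(R)\le k/(\log k)^3$.
\end{lemma}
\begin{proof}
Take the largest block size $b\le(\log k)^8$. If $b\ge(\log k)^3$ then $d(R)\le k/b$ suffices. Otherwise, a minimal block properly containing one of ours has size $bq$ with $q>(\log k)^5$. Then $R$ is conjugate to a full subgroup of $F\wr S_{k/(bq)}$ with $F$ primitive of degree $q$. By Lemma~\ref{crude} and Theorem~\ref{known}(2), $d(R)=O((k/q)\log q)=O(k/(\log k)^4)$.
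\end{proof}

\section{Outline of the proof}

We regard an unknown transitive group $G$ as a full subgroup of $L\wr S_m$, where $L$ is small and the top has few generators. Starting from a subgroup with the same top, we repeatedly adjoin the element of $G$ that enlarges the subgroup most. After $O(n/\log n)$ steps we reach a subgroup $H$ such that $|\langle H,g\rangle:H|\le\sqrt m$ for every $g\in G$. We can afford $O(n)$ bits for each generator of $H$.

For any $g\in G$, the subgroup $H\cap H^g$ now has small index in $H$, and so has long orbits on $[m]$. A group with long orbits has few fixed points on any quotient of a block module. As a result, a further generator of $G$ costs only $O(n/\sqrt{\log n})$ bits. There are $O(n/\sqrt{\log n})$ further generators, and the product is $O(n^2/\log n)$. In Section~\ref{greedsec} we make this precise as a pair of bounds, one for submodules and one for cocycles. In Section~\ref{laysec} we apply them along a chief series of $L$ and deduce Theorems~\ref{thmT} and~\ref{thmP}.

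In Section~\ref{ppsec} we treat prime power degrees, where it is enough to count $p$-groups. We run the same greedy procedure for longer, and find an asymptotically sharp bound for the logarithm of the number of cosets $gH$ that can remain available at the end. Section~\ref{extsec} gives the matching examples.

\section{Greedy submodules and subgroups}
\label{greedsec}

Throughout this section and the next, $m$ is sufficiently large and implied constants are absolute.

\subsection{Subgroups with long orbits}

\begin{lemma}\label{fewgen}
If $J$ is transitive on $[m]$, then so is some subgroup $P\le J$ with $d(P)=O(\log m)$. For $s\ge2$, such a $P$ has at most $2^{O(s\log s\log m)}$ subgroups of index at most $s$.
\end{lemma}
\begin{proof}
Suppose that a subgroup has $r\ge2$ orbits. The setwise stabiliser of each is a proper subgroup of $J$, so by averaging some $g\in J$ moves at least $r/2$ of them. Adjoining $g$ leaves at most $3r/4$ orbits. Iterating gives $P$. A subgroup of index at most $s$ is the stabiliser of $1$ in some action of $P$ on $\lfloor s\rfloor$ points, and there are at most $(\lfloor s\rfloor!)^{d(P)}$ actions.
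\end{proof}

\begin{lemma}\label{fixed}
Let $J$ be transitive on $[m]$, let $K$ be a submodule of a block module $M$, and let $Q\le J$ have index at most $\sqrt m$. Then $Q$ has at most $|M|^{O(1/\sqrt{\log m})}$ fixed points on $M/K$.
\end{lemma}
\begin{proof}
Every orbit of $Q$ on $[m]$ has length at least $m/|J:Q|\ge\sqrt m$. The dual $M^*$ is a direct sum of $Q$-modules, one for each orbit. Filter its submodule $(M/K)^*$ by the partial sums, and apply Theorem~\ref{known}(1) to each factor. This shows that $(M/K)^*$ is generated as a $Q$-module by $O(\dim M/\sqrt{\log m})$ elements. The same bound holds for the dimension of its largest trivial quotient, which is dual to the space of fixed points.
\end{proof}

\subsection{Submodules}

\begin{proposition}\label{submod}
Let $J$ be transitive on $[m]$ and let $M$ be a block module of order $2^\mu$. Then $M$ has at most $2^{O(\mu^2/\log m)}$ submodules.
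\end{proposition}
\begin{proof}
Fix $P\le J$ as in Lemma~\ref{fewgen}, and let $K$ be a submodule. Starting from $0$, adjoin elements of $K$ one at a time, for as long as some element multiplies the order of the submodule generated by more than $\sqrt m$. The resulting submodule $K_0$ has at most $2\mu/\log m$ generators, so there are at most $2^{2\mu^2/\log m}$ possibilities for it.

Let $\Omega$ be the set of elements of $M/K_0$ whose $P$-orbit has length at most $\sqrt m$. This set depends only on $K_0$, and by the stopping rule it contains $K/K_0$. Sorting its elements by their stabilisers in $P$, and using Lemmas~\ref{fewgen} and~\ref{fixed} and $\mu\ge m$, we get
\[ \log|\Omega|=O\bigl(\sqrt m(\log m)^2+\mu/\sqrt{\log m}\bigr)=O\bigl(\mu/\sqrt{\log m}\bigr). \]
By Theorem~\ref{known}(1), $K/K_0$ is generated by $O(\mu/\sqrt{\log m})$ elements of $\Omega$. So each $K_0$ arises from at most $2^{O(\mu^2/\log m)}$ submodules $K$.
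\end{proof}

\subsection{Cocycles}

Let $L$ be a group with
\begin{equation}\label{small}
\log|L|\le m^{1/4},
\end{equation}
and fix a chief series $L=L_0>L_1>\dots>L_s=1$ with factors $A_i=L_{i-1}/L_i$. For $G\le L\wr S_m$, let $G^{(i)}$ be the image of $G$ in $(L/L_i)\wr S_m$, so that $G^{(0)}$ is the top and $G^{(s)}=G$. Put $M_i=A_i^m$. The kernel of $G^{(i)}\to G^{(i-1)}$ is
\[ K_i=G^{(i)}\cap M_i, \]
which we call the $i$th \emph{layer} of $G$. If $A_i$ is abelian, then $M_i$ is a block module for $G^{(i-1)}$ and $K_i$ is a submodule.

\begin{lemma}\label{nonab}
If $G$ is full and $A_i$ is non-abelian, then $K_i$ is trivial or self-normalising in $M_i$, and $d(K_i)=O(\log m)$.
\end{lemma}
\begin{proof}
Each $\gamma_x(K_i)$ is a normal subgroup of $L/L_i$ contained in $A_i$. If $K_i\ne1$, transitivity shows that all of them equal $A_i$. So $K_i$ is a subdirect product of at most $m^2$ copies of a non-abelian simple group $T$. It is therefore a direct product of diagonal subgroups whose supports partition the copies, and such a product is self-normalising. Also $K_i\cong T^j$ with $j\le m^2$. The group $T^j$ is generated by the diagonal copy of $T$ together with, for each binary digit, the diagonal copy supported on the indices where that digit is $1$. Hence $d(K_i)=O(\log m)$.
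\end{proof}

\begin{construction}\label{greedy}
Let $G\le L\wr S_m$ be full with top $R$. Let $H_0$ be generated by preimages in $G$ of minimum generating sets of $R$ and of the layers $K_i$ with $A_i$ non-abelian. Given $H_j$, choose $g\in G$ maximising $|\langle H_j,g\rangle:H_j|$. If this index exceeds $\sqrt m$, put $H_{j+1}=\langle H_j,g\rangle$. Otherwise stop, and put $H=H_j$.
\end{construction}

\begin{lemma}\label{greedlem}
Write $a=a(L)$. The subgroup $H$ has the following properties.
\begin{enumerate}
\item $d(H)\le d(R)+O((a+1)m/\log m)$.
\item $|H:H\cap H^g|\le\sqrt m$ for all $g\in G$.
\item $G$ is generated by $H$ and $O(am/\sqrt{\log m})$ further elements.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{nonab} and \eqref{small}, $d(H_0)\le d(R)+O(m^{1/4}\log m)$. The groups $H_0$ and $G$ have the same top and the same layers for non-abelian $A_i$, so $|G:H_0|\le2^{am}$. The construction therefore stops within $2am/\log m$ steps, giving item 1. Item 2 holds because $|H:H\cap H^g|\le|\langle H,g\rangle:H^g|\le\sqrt m$.

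For each abelian $A_i$, Theorem~\ref{known}(1) gives $O(m\log|A_i|/\sqrt{\log m})$ generators of $K_i$ as a $G^{(i-1)}$-module. Adjoin preimages of all of these to $H$. By induction on $i$, the resulting subgroup maps onto every $G^{(i)}$, which proves item 3.
\end{proof}

For a $G$-module $V$, let $Z^1(G,V)$ be the group of \emph{cocycles}, that is, maps $\delta:G\to V$ with $\delta(gh)=\delta(g)h+\delta(h)$. A cocycle is determined by its values on a generating set.

\begin{proposition}\label{cocycle}
Assume \eqref{small}. Let $G\le L\wr S_m$ be full with top $R$, and let $K$ be a submodule of a block module $M$ for $G$. Then
\[ |Z^1(G,M/K)|\le|M|^{d(R)+O((a(L)+1)m/\log m)}. \]
\end{proposition}
\begin{proof}
Take $H$ from Construction~\ref{greedy}. There are at most $|M|^{d(H)}$ restrictions of cocycles to $H$, so it remains to count the cocycles $\delta$ vanishing on $H$. Let $g\in G$ and $q\in H\cap H^g$, so that $gq=hg$ for some $h\in H$. Then
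\[ \delta(g)q=\delta(gq)=\delta(hg)=\delta(g). \]
Thus $\delta(g)$ is fixed by $H\cap H^g$. By Lemma~\ref{greedlem}(2) and Lemma~\ref{fixed} with $J=H$, it has at most $|M|^{O(1/\sqrt{\log m})}$ possible values. By Lemma~\ref{greedlem}(3), $\delta$ is determined by $O(a(L)m/\sqrt{\log m})$ such values. So at most $|M|^{O(a(L)m/\log m)}$ cocycles vanish on $H$.
\end{proof}

\section{Determining a group from its layers}
\label{laysec}

\subsection{Full subgroups}

We now reveal a full subgroup one layer at a time. The non-abelian layers are handled by familiar arguments (compare \cite{JP}); the gain comes from the abelian ones.

\begin{proposition}\label{giventop}
Assume \eqref{small}, write $a=a(L)$, and let $R\le S_m$ be transitive. The number of full subgroups of $L\wr S_m$ with top $R$ is at most
\[ 2^{am\,d(R)+O((a+1)^2m^2/\log m)}. \]
\end{proposition}
\begin{proof}
Suppose that $J=G^{(i-1)}$ is known, and let $E$ be its preimage in $(L/L_i)\wr S_m$, so that $E=G^{(i)}M_i$. We count the possibilities for $G^{(i)}$.

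First let $A_i$ be abelian, and put $\mu_i=\log|M_i|$. By Proposition~\ref{submod} there are $2^{O(\mu_i^2/\log m)}$ choices for $K_i$. The group $G^{(i)}/K_i$ is a complement to $M_i/K_i$ in $E/K_i$, and there are at most $|Z^1(J,M_i/K_i)|$ complements. We bound this by Proposition~\ref{cocycle}, with $L/L_{i-1}$ in place of $L$. Since the $\mu_i$ sum to $am$, the abelian layers together contribute at most the stated bound.

Now let $A_i$ be non-abelian. If $K_i\ne1$, then $G^{(i)}=N_E(K_i)$ by Lemma~\ref{nonab}, and there are at most $|M_i|^{O(\log m)}=2^{O(m^{5/4}\log m)}$ choices for $K_i$.

If $K_i=1$, identify $G^{(i)}$ with $J$ as an abstract group, and fix $t_x\in J$ taking $1$ to $x$. By \eqref{coord}, $G^{(i)}$ is determined by the $m$ elements $\gamma_1(t_x)\in L/L_i$ and the surjection $\gamma_1:J_1\to L/L_i$. The preimage $D$ of $A_i$ under this surjection is known from $J$. As $A_i$ has trivial centre, $\ker\gamma_1$ is the intersection of $D$ with the centraliser of the chief factor $D/\ker\gamma_1$ of $J_1$. By the Jordan--H\"older theorem there are at most $\log|J_1|\le m^2$ centralisers of chief factors. Given the kernel, there are at most $|\Aut(L/L_i)|\le2^{(\log|L|)^2}$ surjections. So this case gives $2^{O(m^{5/4})}$ possibilities.

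There are at most $m^{1/4}$ layers, so the non-abelian ones contribute a factor of $2^{O(m^{3/2}\log m)}$ in all.
\end{proof}

Theorem~\ref{thmT} is the case $F=1$ of the following result.

\begin{theorem}\label{master}
Let $k\ge2$ and let $F$ be a group with $\log|F|\le k^{1/5}$. Then $F\wr S_k$ has at most $2^{O((a(F)+1)^2k^2/\log k)}$ full subgroups.
\end{theorem}
\begin{proof}
We may assume that $k$ is large. Let $G$ be full, and apply Lemma~\ref{toplem} to its top to obtain $b$ and $R\le S_m$, where $m=k/b$. After conjugation, $G\le(F\wr S_b)\wr S_m$. By Lemma~\ref{embed}, a further conjugate is a full subgroup of $L\wr S_m$ with top $R$, where $L$ is a full subgroup of $F\wr S_b$. Since $b\le(\log k)^8$, we have $\log|F\wr S_b|\le m^{1/4}$ and $\log m\ge\frac12\log k$. Lemma~\ref{crude} and \eqref{atrans} give
\[ (a(L)+1)m\le(a(F)+5)k. \]
There are at most $k$ choices for $b$, at most $2^{\sqrt m}$ for $L$, at most $(k!)^{k/(\log k)^3}$ for $R$, and $2^{O(k^{6/5})}$ for the conjugating element. Proposition~\ref{giventop} completes the proof.
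\end{proof}

\subsection{Proof of Theorem \ref{thmP}}

\begin{proof}[Proof of Theorem \ref{thmP}]
Put $\ell=\log n$, which we may assume is large. We must show that $\pr(n)\le2^{O(\ell^2/\log\ell)}$. By Theorem~\ref{known}(6), we may discard the primitive groups $G$ with $d(G)=O(\ell/\log\ell)$.

Suppose first that $G$ is affine, so that $G=V\rtimes J$ with $|V|=n$ and $J\le\GL(V)$ irreducible over a prime field. Choose a decomposition of $V$ as a direct sum of $k$ non-zero subspaces permuted by $J$, with $k$ maximal; note that $k\le\ell$. The stabiliser of a summand $U$ induces an irreducible primitive group $F\le\GL(U)$, and $J$ is conjugate in $\GL(V)$ to a full subgroup of $F\wr S_k$.

By Lemma~\ref{crude} and Theorem~\ref{known}(2), $d(G)\le1+d(J)=O(k\log\ell)$. So we may assume that $k>\ell/(\log\ell)^2$. Then $\log|U|=\ell/k<(\log\ell)^2$, and hence $\log|\GL(U)|\le(\log\ell)^4\le k^{1/5}$. There are at most $\ell\,2^{(\log\ell)^8}$ choices for $k$ and $F$. Theorem~\ref{known}(3), applied to $U\rtimes F$, gives $a(F)\le4\ell/k$. By Theorem~\ref{master} there are $2^{O(\ell^2/\log\ell)}$ choices for $J$ up to conjugacy.

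If $G$ is not affine, it has a minimal normal subgroup $N=T^k$ with $T$ non-abelian and simple. The O'Nan--Scott theorem \cite[Chapter~4]{DM} gives $n\ge\mu(T)^{k/2}$, so $k\le\ell$ and $|\Out(T)|=O(\ell/k)$. The image $J$ of $G$ in $\Out(N)=\Out(T)\wr S_k$ has transitive top. By Lemma~\ref{embed}, we may take it to be full in $F\wr S_k$ for some $F\le\Out(T)$.

The kernel $N\times C_G(N)$ of $G\to J$ is isomorphic to $T^k$ or $T^{2k}$. Thus Lemma~\ref{crude} gives $d(G)=O(k\log\ell)$, and we may again assume that $k>\ell/(\log\ell)^2$. As $T$ is $2$-generated and acts primitively on $\mu(T)\le n$ points, there are $n^{O(1)}$ choices for $T$, and then $n^{O(1)}$ for $k$ and $F$. We have $\log|F|\le k^{1/5}$ and $a(F)=O(\ell/k)$, so Theorem~\ref{master} leaves $2^{O(\ell^2/\log\ell)}$ choices for $J$.

Let $\tilde J$ be the preimage of $J$ in $\Aut(N)$. If $C_G(N)=1$ then $G\cong\tilde J$, and by Theorem~\ref{known}(7) this group has $n^{O(1)}$ inequivalent faithful primitive actions of degree $n$. If $C_G(N)\ne1$, then $N$ and $C_G(N)$ are both regular, and $G$ is $N\rtimes\tilde J$ in its natural action on $N$. In either case the required bound follows.
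\end{proof}

\section{Groups of prime power degree}
\label{ppsec}

\subsection{Some preparatory results}

Fix a prime $p$ and let $n$ be a large power of $p$. From now on implied constants may depend on $p$, and $o(1)$ terms are uniform over the groups considered. Write $n=bm$, where $b$ is the least power of $p$ that is at least $(\log n)^3$, and let $m=p^k$. Thus $k\sim\log_pn$. Put
\[ \sigma^2=\frac{(p^2-1)k}{12},\qquad w=\frac{n}{p\,\sigma\sqrt{2\pi}},\qquad\text{so that}\qquad\frac{w^2}{4}=\frac{c_pn^2}{k}. \]

Identify $[m]$ with $\Lambda=\{0,\dots,p-1\}^k$. Let $W$ be the group of all permutations of $\Lambda$ that add to each coordinate $x_i$, modulo $p$, a function of $x_1,\dots,x_{i-1}$. Let $L$ be a Sylow $p$-subgroup of $S_b$. Then $L\wr W$ is a Sylow $p$-subgroup of $S_n$, and we have $|L|\le p^b$ and $|L\wr W|\le p^n$. Write $B=L^\Lambda$ for the base group.

For $I,J\in\Lambda$, we write $J\le I$ for the coordinatewise order and $I\vee J$ for the coordinatewise maximum; $e_i$ is the $i$th unit vector. Call $I$ \emph{balanced} if the number of occurrences of each symbol differs from $k/p$ by at most $k^{2/3}$. By the Chernoff bound, the proportion of unbalanced vectors is $\exp(-\Omega(k^{1/3}))$.

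For $x,I\in\Lambda$ and $1\le j\le p-1$, define
\begin{align*}
S_{i,j}(x)&=\{y\in\Lambda: y_l=x_l\text{ for all }l<i,\ \ y_i\equiv x_i-j \pmod p\},\\
S_I(x)&=\bigcup_{i=1}^k\ \bigcup_{1\le j\le I_i}S_{i,j}(x).
\end{align*}
Then $S_I(x)g=S_I(xg)$ for all $g\in W$, and $S_x(x)$ is the set of points that come before $x$ in lexicographic order.

\begin{definition}
Let $H\le L\wr W$ have transitive top. For $I,x\in\Lambda$, define the subgroup
\[ H(I,x)=\{\gamma_x(u):u\in H\cap B,\ u\text{ is trivial on }S_I(x)\}\le L. \]
The \emph{profile} of $H$ is the function $f_H(I)=\log_p|H(I,x)|$.
\end{definition}

The profile does not depend on $x$, because $H(I,xh)$ is the conjugate of $H(I,x)$ by $\gamma_x(h)$ for $h\in H$. When $x$ is fixed we write $H(I)$. This is a non-abelian version of the leading coordinate arguments used for modules in \cite{BKR,Tra}. Directly from the definition,
\begin{equation}\label{comm}
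H(I)\le H(J)\ \text{ if }J\le I,\qquad [H(I),H(J)]\le H(I\vee J)\ \text{ for all }I,J.
\end{equation}
Running through the coordinates in lexicographic order gives $|H\cap B|=\prod_x|H(x,x)|$, that is,
\begin{equation}\label{order}
\log_p|H\cap B|=\sum_{I\in\Lambda}f_H(I).
\end{equation}
The first lemma will show that the greedy procedure makes large gains until it has almost exhausted the group.

\begin{lemma}\label{gap}
Let $H\le G\le L\wr W$ have the same transitive top. Suppose that $\log_p|\langle H,g\rangle:H|\le k^{3/2}$ for all $g\in G$. Then $\log_p|G:H|=O(nk^{-1/3})$.
\end{lemma}
\begin{proof}
Fix $x$. Let $I$ be balanced, and form $J$ by changing a uniformly random pair of its $1$s to $0$s. There are $\Omega(k^2)$ possible outcomes.

Let $y\in G(I)$, say $y=\gamma_x(g)$ with $g\in G\cap B$ trivial on $S_I(x)$, and put $H^+=\langle H,g\rangle$. Then $y\in H^+(J)$ for every outcome $J$. By \eqref{order}, $H^+(J)\ne H(J)$ for at most $k^{3/2}$ vectors $J$. Hence $y\in H(J)$ with probability $1-O(k^{-1/2})$.

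Take a composition series $1=Y_0<\dots<Y_e=G(I)$, where $e=f_G(I)\le b$, and elements $y_i\in Y_i\setminus Y_{i-1}$. Since $f_H(J)$ is at least the number of $y_i$ lying in $H(J)$,
\[ f_G(I)\le\E f_H(J)+O(bk^{-1/2}). \]
Sum this over balanced $I$. A vector $J$ with $k_0$ zeros and $k_1$ ones receives total weight at most $\binom{k_0}2/\binom{k_1+2}2$, and this ratio is $1+O(k^{-1/3})$ if $J$ occurs at all. The unbalanced $I$ contribute negligibly to $\sum_If_G(I)$, and $\sum_Jf_H(J)\le n$. So $\sum_If_G(I)\le\sum_Jf_H(J)+O(nk^{-1/3})$, and \eqref{order} gives the result.
\end{proof}

Let $Z(I)=\sum_i\bigl(I_i-\frac{p-1}2\bigr)$. For uniformly random $I$, this has mean $0$ and variance $\sigma^2$. Although a profile can fall by as much as $\log_p|L|$ overall, we next show that across the middle levels of $\Lambda$ it loses on average little more than an abelian quotient.

\begin{lemma}\label{window}
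If $H\le L\wr W$ has transitive top, then
\[ -\frac1m\sum_{I\in\Lambda}f_H(I)Z(I)\le(1+o(1))\,\frac bp\cdot\frac{\sigma}{\sqrt{2\pi}}. \]
\end{lemma}
\begin{proof}
The positive and negative parts $Z^+$ and $Z^-$ have the same mean $\zeta$, and $\zeta\sim\sigma/\sqrt{2\pi}$ by the central limit theorem. Let $I$ and $J$ be random vectors with distributions proportional to $Z^-$ and $Z^+$ respectively. The left side equals $\zeta\,\E[f_H(I)-f_H(J)]$, so we must bound this expectation by $b/p+o(b)$.

Both distributions are invariant under permuting the coordinates. We may therefore couple them by sampling independently, sorting each vector into increasing order, and applying the same uniformly random permutation to both. Their densities with respect to the uniform distribution are $O(k)$, so both vectors are balanced with probability $1-o(1)$. The remaining event contributes $o(b)$. Condition on the two sorted vectors, and suppose that they are balanced.

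The sorted vectors agree outside a set $D_0$ of $s=\lceil p^2k^{2/3}\rceil$ places. Let $r=\lfloor k^{1/4}\rfloor$. Choose sets $D_1,\dots,D_r$ of $s$ places each, disjoint from each other and from $D_0$, on which the first vector equals $p-1$. After the random permutation, the sequence $(D_0,\dots,D_r)$ is exchangeable. Let $E_j\in\Lambda$ equal $p-1$ on $D_j$ and $0$ elsewhere, and put $X_j=H(E_j)$. Then $E_j\le I$ for $j\ge1$, and $J\le I\vee E_0$.

Put $C_j=X_1\cap\dots\cap X_j$, with $C_0=L$, and let $\eta_j=\E\log_p|C_j:C_j\cap X_0|$. The $\eta_j$ are non-increasing. By exchangeability, $\eta_j=\E\log_p|C_j:C_{j+1}|$ for $j<r$, and these terms sum to at most $b$. Hence $\eta_r\le b/r$.

Let $Y=H(I)\cap X_0$. Since $H(I)\le C_r$, we have $\E\log_p|H(I):Y|\le b/r$. By \eqref{comm}, $[Y,Y]\le H(I\vee E_0)\le H(J)$. Theorem~\ref{known}(4) now gives
\[ f_H(I)-f_H(J)\le\log_p|H(I):Y|+\log_p|Y:[Y,Y]|\le\log_p|H(I):Y|+b/p. \]
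Taking expectations completes the proof.
\end{proof}

\subsection{Cosets that enlarge a subgroup only slightly}

Put $\tau=k^{3/4}$. For $H\le L\wr W$ with transitive top, define
\[ \Omega(H)=\{gH: g\in B,\ |\langle H,g\rangle:H|\le p^\tau\}. \]

\begin{proposition}\label{omega}
We have $\log_p|\Omega(H)|\le(1+o(1))w$.
\end{proposition}
\begin{proof}
Take $P\le H$ as in Lemma~\ref{fewgen}. The stabiliser in $P$ of a coset $gH\in\Omega(H)$, under left multiplication, has index at most $p^\tau=n^{o(1)}$. There are $p^{o(w)}$ subgroups of such index. So it suffices to fix one of them, $Q$, and to count the set $\mathcal F$ of cosets $gH$ with $g\in B$ and $Q^g\le H$.

For $x\in\Lambda$, call $i\in[k]$ \emph{good} if some element of $Q$ takes $x$ into $S_{i,1}(x)$. The elements of $Q$ that preserve the first $i-1$ coordinates of $x$ act on the $i$th by translations, and they act non-trivially exactly when $i$ is good. So if there are $j$ good indices, the $Q$-orbit of $x$ has length $p^j$. This length is at least $m/p^\tau$, so all but at most $\tau$ indices are good.

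Say that two cosets in $\mathcal F$ \emph{agree} on a subset of $\Lambda$ if they have representatives in $B$ with the same coordinates there. This is an equivalence relation. For $x_i\ge1$ put $\nabla_i(x)=f_H(x-e_i)-f_H(x)\ge0$. We claim that if $i$ is good for $x$ and $x_i\ge1$, then each class for agreement on $S_x(x)$ splits into at most $p^{\nabla_i(x)}$ classes for agreement on $S_x(x)\cup\{x\}$.

To see this, fix a coset $gH$ in the class, with $g\in B$. Every member has the form $guH$ with $u\in B$ trivial on $S_x(x)$. As $Q^g$ and $Q$ have the same top, there is $q\in Q^g$ with $xq\in S_{i,1}(x)$. Both $q$ and $u^{-1}qu$ lie in $H$, so
\[ v=u^{-1}\,(quq^{-1})\in H\cap B. \]
Now $S_{l,j}(xq)$ equals $S_{l,j}(x)$ if $l<i$, equals $S_{i,j+1}(x)$ if $l=i$ and $j<x_i$, and is contained in $S_{i,1}(x)$ if $l>i$. Thus $q$ maps $S_{x-e_i}(x)\cup\{x\}$ into $S_x(x)$, and so $quq^{-1}$ is trivial on the former set. It follows that $v$ is trivial on $S_{x-e_i}(x)$ and that $\gamma_x(v)=\gamma_x(u)^{-1}$. Hence $\gamma_x(u)\in H(x-e_i,x)$. The class of $guH$ for agreement on $S_x(x)\cup\{x\}$ is determined by the coset $\gamma_x(u)H(x,x)$, and the claim follows.

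We now refine the classes one point at a time, in lexicographic order. At an unbalanced point we use the trivial bound $|L|$ for the number of parts; these points contribute $o(w)$ to $\log_p|\mathcal F|$. At a balanced point we average the claim over the good $i$ with weights $\theta(x_i)$, where $\theta(j)=j(p-j)/2$. Terms with $x_i=0$ have weight zero and are omitted. The mean of $\theta$ on $\{0,\dots,p-1\}$ is $(p^2-1)/12$, so the weights of the good indices sum to $(1+o(1))\sigma^2$. As all $\nabla_i(x)$ are non-negative,
\[ \log_p|\mathcal F|\le o(w)+\frac{1+o(1)}{\sigma^2}\sum_{x\in\Lambda}\sum_{i=1}^k\theta(x_i)\nabla_i(x). \]
Since $\theta(0)=\theta(p)=0$ and $\theta(j+1)-\theta(j)=\frac{p-1}2-j$, summation by parts turns the double sum into $-\sum_xf_H(x)Z(x)$. (For $p=2$ this is the usual formula for the total influence of a monotone function.) By Lemma~\ref{window},
\[ \log_p|\mathcal F|\le o(w)+\frac{1+o(1)}{\sigma^2}\cdot\frac{mb\,\sigma}{p\sqrt{2\pi}}=(1+o(1))w.\qedhere \]
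\end{proof}

\subsection{The upper bound in Theorem \ref{thmS}}

\begin{proposition}\label{pgroups}
There are at most $p^{(1+o(1))w^2/4}$ transitive $p$-subgroups of $S_n$, and each can be generated by $(1+o(1))w$ elements.
\end{proposition}
\begin{proof}
At the cost of a factor $n!$, consider only transitive groups $G\le L\wr W$. Start with a subgroup of $G$ having the same top and at most $m$ generators. Adjoin elements greedily as in Construction~\ref{greedy}, but now stop when the largest available index is at most $p^\tau$. Call the result $H$.

Within $nk^{-3/2}$ steps, the hypothesis of Lemma~\ref{gap} holds. After that there are $O(nk^{-1/3}/\tau)=O(nk^{-13/12})$ further steps. So $d(H)=o(n/k)$, and there are $p^{o(n^2/k)}=p^{o(w^2)}$ possibilities for $H$.

Fix $H$, and write $|\Omega(H)|=p^\omega$ and $|G:H|=p^j$. Since $G=(G\cap B)H$, every coset of $H$ in $G$ belongs to $\Omega(H)$. Thus $j\le\omega$, and Proposition~\ref{omega} gives $d(G)\le d(H)+j\le(1+o(1))w$.

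The quotient $G/H\Phi(G)$, where $\Phi$ denotes the Frattini subgroup, is elementary abelian of rank at most $j$. So $j$ independent uniformly random cosets of $H$ in $G$, together with $H$, generate $G$ with probability at least $\prod_{i\ge1}(1-p^{-i})>1/4$. Each $G$ is therefore generated in this way by at least $p^{j^2}/4$ of the $p^{j\omega}$ tuples in $\Omega(H)^j$. The number of groups $G$ giving rise to $H$ is at most
\[ \sum_{0\le j\le\omega}4p^{j(\omega-j)}\le4(\omega+1)p^{\omega^2/4}\le p^{(1+o(1))w^2/4}.\qedhere \]
\end{proof}

\begin{lemma}\label{sylow}
A transitive group $G$ of degree $n$ is generated by a transitive $p$-subgroup and at most $2n/(\log n)^3$ further elements.
\end{lemma}
\begin{proof}
A Sylow $p$-subgroup $P$ of $G$ is transitive, as $n$ is a power of $p$. By Lemmas~\ref{toplem} and~\ref{embed}, we may regard $G$ as a full subgroup of $F\wr S_{n/q}$, where $F\le S_q$, $q\le(\log n)^8$, and the top has at most $n/(\log n)^3$ generators. Adjoin preimages of these generators to $P$, and consider the layers $K_i\le M_i$ given by a chief series of $F$ with factors $A_i$.

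If $A_i$ is a $p$-group, then $K_i$ is a normal $p$-subgroup of $G^{(i)}$ and lies in $P^{(i)}$. If $A_i$ is abelian of order prime to $p$, then by Maschke's theorem $K_i$ is a quotient of $M_i$ as a $P$-module. Since $P$ permutes the summands transitively, $K_i$ is generated as a $P$-module by at most $\log|A_i|$ elements. If $A_i$ is non-abelian, then $d(K_i)=O(\log n)$ by Lemma~\ref{nonab}. Adjoining preimages of these $O(\log|F|\log n)$ elements gives all of $G$.
\end{proof}

The further elements in Lemma~\ref{sylow} can be chosen in at most $(n!)^{2n/(\log n)^3}=p^{o(w^2)}$ ways. With Proposition~\ref{pgroups}, this gives
\[ t(n)\le p^{(1+o(1))w^2/4}=p^{(c_p+o(1))n^2/\log_pn}, \]
which is the upper bound in Theorem~\ref{thmS}.

\section{Extremal examples}
\label{extsec}

The following groups are of the kind used in \cite{KN,Pyb,PS}. We include the calculation in order to identify the constant.

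Let $j$ be large and $m=p^j$. Let $V_h$ be the space of functions $\F_p^j\to\F_p$ given by polynomials of degree at most $h$, and take $h=\lfloor j(p-1)/2\rfloor$. The dimension $\rho$ of $V_h/V_{h-1}$ is the number of vectors in $\{0,\dots,p-1\}^j$ with sum $h$. By the local limit theorem,
\[ \rho\sim m\sqrt{\frac{6}{\pi(p^2-1)j}}. \]
Translations act trivially on $V_h/V_{h-1}$. So each of the at least $p^{\lfloor\rho^2/4\rfloor}$ subspaces $K$ with $V_{h-1}\le K\le V_h$ gives a subgroup $G_K=K\rtimes\F_p^j$ of $C_p\wr\F_p^j$. As $K$ contains the constants, $G_K$ is transitive of degree $n=pm$. Here $\rho\sim w$ and $n!=p^{o(w^2)}$, so $t'(n)\ge p^{(1+o(1))w^2/4}$. This completes the proof of Theorem~\ref{thmS}.

For primitive groups, take $p=2$ and let $G_K$ act on $\F_3^m$ by signed permutation matrices. The coordinate lines afford distinct characters of $K$ and are permuted transitively. Hence $G_K$ is irreducible, and $\F_3^m\rtimes G_K$ is primitive of degree $n=3^m$. Two such primitive groups are conjugate only if the linear groups are conjugate in $\GL_m(3)$. If a matrix conjugates $G_K$ to another member of the family, then the preimages of the coordinate lines form a single $G_K$-orbit. There are thus at most $3^m2^mm!$ such matrices. It follows that $\pr(n)\ge2^{\Omega(m^2/\log m)}=n^{\Omega(\log n/\log\log n)}$, so Theorem~\ref{thmP} is sharp up to the value of $C$.

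Finally, $G_{V_h}$ has an elementary abelian quotient of rank at least $\rho$. Together with Proposition~\ref{pgroups} and Lemma~\ref{sylow}, this supplies the constant in the generation problem of Kov\'acs and Newman \cite{KN} for prime power degrees.

\begin{corollary}
As $n\to\infty$ through powers of a prime $p$, the maximum of $d(G)$ over transitive groups $G$ of degree $n$ is $(2\sqrt{c_p}+o(1))\,n/\sqrt{\log_pn}$.
\end{corollary}

We have not determined the best constants in Theorems~\ref{thmT} and~\ref{thmP}. In particular, we do not know whether $t(n)\le2^{(1/(8\pi)+o(1))n^2/\log n}$ holds for all degrees $n$.

\end{document}
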